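\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\Wulff}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\essinf}{\operatorname*{ess\,inf}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Local well-posedness and instant fattening]{Local well-posedness and instant fattening for the crystalline mean curvature flow of smooth surfaces}
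\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The level set crystalline mean curvature flow is known to exist and to be unique up to fattening. We ask whether a smooth closed surface determines an evolving \emph{surface} for a short time. In $\R^3$ the answer is positive for every real-analytic surface and every crystalline anisotropy. More generally, it is positive in any dimension if the normal does not rotate along flat pieces parallel to the faces of the Wulff shape. This follows from a locality property of the flow.

For $C^\infty$ surfaces the answer is negative. We construct a smoothly embedded sphere in $\R^3$ whose flow by the cubic crystalline curvature develops an interior instantly, for every mobility.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the local-in-time unique solvability of the motion of a closed surface by its crystalline mean curvature. Let $n\geq2$ and let $W$ be a \emph{crystalline anisotropy}, that is, the support function of a convex polytope $\Wulff\subset\R^n$, the \emph{Wulff shape}, with the origin in its interior. We study the law
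\begin{equation}\label{law}
V=m(\nu)(\kappa_W+c).
\end{equation}
Here $V$ is the velocity in the direction of the outer unit normal $\nu$, $\kappa_W=-\divo\nabla W(\nu)$ is the crystalline mean curvature, the \emph{mobility} $m$ is a positive Lipschitz function on the unit sphere, and $c\in\R$. With $M(p):=|p|\,m(p/|p|)$ and $M(0):=0$, the level set equation of \eqref{law} is
\begin{equation}\label{lse}
u_t=M(\nabla u)\big(\divo\nabla W(\nabla u)-c\big)\qquad\text{in }\R^n\times(0,\infty).
\end{equation}
Given a bounded open set $E_0$ with boundary $\Sigma$, let $u_0$ be its signed distance function, negative in $E_0$ and truncated at $\pm1$. Y.~Giga and N.~Po\v z\'ar \cite{GP16,GP18} proved that \eqref{lse} has a unique viscosity solution $u$ with initial data $u_0$. We call
\[
\Sigma_t:=\{x:u(x,t)=0\}
\]
the \emph{front}. If the front has interior points, it is said to \emph{fatten}. Surfaces that start arbitrarily close to $\Sigma$, on its two sides, then stay a definite distance apart somewhere, and $\Sigma$ does not determine an evolving surface.

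For a smooth elliptic anisotropy, the classical solution prevents a smooth $\Sigma$ from fattening until the first singular time. A crystalline flow has no classical solution to serve this purpose. Moreover, its speed is nonlocal along flat pieces of the surface that are parallel to faces of $\Wulff$. We will see that short-time uniqueness depends on how the normal behaves along these pieces.

For $p\in\R^n$, the subdifferential $\partial W(p)$ is the face of $\Wulff$ on which $\xi\mapsto\xi\cdot p$ is maximal. Let $Z(p)$ be the linear space parallel to its affine hull.

\begin{definition}\label{de:untwisted}
Suppose that $E_0$ has $C^1$ boundary $\Sigma$. For $x\in\Sigma$ set $Z_x:=Z(\nu(x))$, and let $K_x$ be the connected component of $x$ in
\[
\{y\in\Sigma\cap(x+Z_x):\ \nu(y)\perp Z_x\}.
\]
We say that $\Sigma$ is \emph{untwisted} if $\nu$ is constant on $K_x$ for every $x\in\Sigma$.
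\end{definition}

The condition holds automatically at $x$ if $\dim Z_x$ is $0$ or $n-1$. Thus a surface in $\R^3$ is untwisted unless it contains a line segment, parallel to an edge of $\Wulff$, along which the tangent plane rotates. Our first result is the following.

\begin{theorem}[Local well-posedness]\label{th:wellposed}
Let $W$ be a crystalline anisotropy, and let $E_0\subset\R^n$ be a bounded open set whose boundary $\Sigma$ is of class $C^{n-1}$ and untwisted. Then there is $T>0$ such that the following holds for $0\leq t\leq T$.
\begin{enumerate}
\item[(a)] The front $\Sigma_t$ is a compact Lipschitz hypersurface, and it is the boundary of both $\{u(\cdot,t)<0\}$ and $\{u(\cdot,t)>0\}$. In finitely many time-independent charts it is the graph of a function $v$ with $|\nabla v|\leq1$ and $|v_t|\leq Ct^{-1/2}$.
\item[(b)] If the signed distance functions of bounded open sets $E_0^i$ converge uniformly to that of $E_0$, then their fronts at time $t$ converge to $\Sigma_t$ in the Hausdorff distance.
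\end{enumerate}
\end{theorem}

A compact real-analytic surface contains no segment, since it would otherwise contain the whole line. Hence we have:

\begin{corollary}\label{co:analytic}
For every crystalline anisotropy, the flow \eqref{law} of a closed embedded real-analytic surface in $\R^3$ is locally well-posed in the sense of Theorem~\ref{th:wellposed}.
\end{corollary}

The hypothesis is also generic in every dimension, although we will not use this. Indeed, if $K_x\neq\{x\}$, then the height of $\Sigma$ over $x+Z_x$ has a non-isolated critical point, which is a condition of infinite codimension \cite{To}.

Theorem~\ref{th:wellposed} is obtained by identifying the domain of dependence of the flow.

\begin{theorem}[Locality]\label{th:locality}
Let $E_0$ be as in Theorem~\ref{th:wellposed} and let $x_0\in\Sigma$. If a bounded open set coincides with $E_0$ in a neighborhood of $K_{x_0}$, then its front coincides with $\Sigma_t$ in a fixed neighborhood of $x_0$ for all small $t$.
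\end{theorem}

One might expect the assumption on twisting to be technical. Our last result shows that it cannot be removed.

\begin{theorem}[Instant fattening]\label{th:fattening}
Let $n=3$, $W(p)=|p_1|+|p_2|+|p_3|$ and $c=0$. There is a bounded open set $E_0$, whose boundary is a $C^\infty$ embedded sphere, with the following property. For every mobility $m$ there are $c_0,T>0$ such that
\[
[-a(t),a(t)]^2\times[\tfrac12,1]\subset\Sigma_t\quad\text{for }0<t<T,\qquad\text{where }a(t):=\frac{c_0t}{|\log t|}.
\]
\end{theorem}

By the comparison principle, the evolution of any set that compactly contains $E_0$ covers this box, while the evolution of any set compactly contained in $E_0$ misses it. Therefore, as a flow of surfaces in $\R^3$, the crystalline mean curvature flow is locally well-posed at analytic data but ill-posed in $C^\infty$. In particular, the qualification ``up to fattening'' in the existing theory is needed even for smooth data and arbitrarily short times.

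\subsection{Relationship to the instability of the helicoid}
We explain the mechanism behind Theorem~\ref{th:fattening} informally. The solid helicoid $\{x\cos z+y\sin z<0\}$ is formally stationary for the cubic anisotropy. A line parallel to its axis leaves the solid and enters it again half a turn later. Filling the gaps on the lines over the square $[0,a]^2$ therefore saves the energy $2a^2$. To avoid creating energy in the other two directions, one must also fill the valleys of the saddles at $z=0$ and $z=\pi/2$ up to height $a$. This produces facets of area about $a|\log a|$. The gradient flow for $a$ then has the form $a'\approx1/|\log a|$. Besides $a\equiv0$, this has a solution of size $t/|\log t|$.

On a compact surface the straight lines through the saddles must end, and their ends cause disturbances of size $t$, which is larger than $t/|\log t|$. Our surface screens them off by means of six flat squares that move only by $O(t^{3/2})$.

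\subsection{Literature overview}
The crystalline flow goes back to S.~Angenent and M.~E.~Gurtin \cite{AG} and J.~Taylor \cite{Ta}; see \cite{GP22} for a survey. In the plane, a level set theory was developed by M.-H.~Giga and Y.~Giga \cite{GG}, and A.~Chambolle and M.~Novaga \cite{CN} proved short-time existence and uniqueness of regular solutions. In higher dimensions, G.~Bellettini and Novaga \cite{BN} showed that regular flows are unique. The existence of such flows is known for convex sets \cite{BCCN} and in particular examples, such as the breaking facet of \cite{BNP}.

For general initial sets, the level set method of \cite{CGG,ES} was extended to crystalline anisotropies in \cite{GP16,GP18,GP20}. A different approach, based on distance functions, is due to Chambolle, M.~Morini, Novaga and M.~Ponsiglione \cite{CMP,CMNP}. Both theories leave open whether a given smooth surface fattens at once. Comparison with dilations or translations excludes this for strictly star-shaped sets and for entire Lipschitz graphs; see \cite{CKN} for the latter. Lipschitz regularity under a global reflection property is obtained in \cite{KKP}. The interior gradient estimate of \cite{Cl}, which could be used to localize such arguments, requires a smooth anisotropy with additional structure.

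Instant fattening is classical for singular initial data such as a figure eight \cite{ES,GP22}. For the isotropic flow a smooth surface can fatten as well \cite{IW}, but only after a singularity has formed. To our knowledge, Theorem~\ref{th:wellposed} is the first non-fattening result for the crystalline flow of closed surfaces that applies to a given surface without a global condition on its shape, and Theorem~\ref{th:fattening} is the first example of instant fattening of a smooth closed surface under this flow. We do not claim that the fronts in Theorem~\ref{th:wellposed} are regular in the stronger sense of \cite{BN}, nor that every twisted surface fattens.

\subsection*{Outline}
In Section~\ref{sec:graph} we bound the speed of a Lipschitz graph and show that the graph can be bent in the directions in which the operator does not diffuse. Section~\ref{sec:local} proves Theorems~\ref{th:wellposed} and~\ref{th:locality} by induction on the dimension of the faces of $\Wulff$. Section~\ref{sec:barriers} gives a criterion for a moving set to be a barrier, which we use in Section~\ref{sec:example} to prove Theorem~\ref{th:fattening}.

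\section{Evolution of a single graph}\label{sec:graph}

We will compare solutions on small domains, and so we first replace \eqref{lse} by local equations. The regularization has to respect the faces of $\Wulff$. Fix a convex $\theta\in C^\infty(\R)$ with $\theta=0$ on $(-\infty,0]$, $\theta'>0$ on $(0,\infty)$ and $\theta(1)=1$. For $j\geq2$ set $\theta_j(s):=\theta(1+j(s-1))$, and let $W_j$ be the gauge of the convex body
\[
\Big\{p:\ \sum_{\xi}\theta_j(\xi\cdot p)\leq1\Big\},
\]
where $\xi$ runs over the vertices of $\Wulff$. Then $W_j$ is smooth away from the origin, and $W\leq W_j\leq\frac j{j-1}W$. Consider the equation
\begin{equation}\label{lse-j}
u_t=M(\nabla u)\big(\tr[\nabla^2W_j(\nabla u)\nabla^2u]-c\big).
\end{equation}
It is covered by the classical theory \cite{CGG,G06}. In particular, the comparison principle holds in bounded cylinders, and a continuous nondecreasing function of a subsolution is a subsolution.

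The solutions $u_j$ of \eqref{lse-j} with initial data $u_0$ converge locally uniformly to $u$. For smooth anisotropies with strictly convex unit balls this is \cite[Theorem~1.5 and Section~4.4]{GP18}. We apply that result to $W_j+\delta_j|\cdot|$, where $\delta_j\to0$ is chosen, by the classical stability theorem, so that the corresponding solution is within $1/j$ of $u_j$ for $|x|,t\leq j$.

Next we fix a unit vector $\nu_0$ and introduce coordinates adapted to it. Let $F:=\partial W(\nu_0)$, $Z:=Z(\nu_0)$ and $Y:=(Z+\R\nu_0)^\perp$, so that $\nu_0^\perp=Z\oplus Y$. Let $e$ be a vertex of $F$. Since $e\cdot\nu_0>0$, we can write
\[
x=\bar x+x_ne,\qquad \bar x=x'+y,\qquad x'\in Z,\ y\in Y,\ x_n\in\R.
\]
For $q\in\nu_0^\perp$, let $q'$ be its component in $Z$, and let $p(q)$ be the gradient of the linear function $x\mapsto x_n-q\cdot\bar x$. Note that $p(0)=\nu_0/W(\nu_0)$. Set $\hat W_j(q):=W_j(p(q))$ and $\hat M(q):=M(p(q))$. If $v$ is a viscosity supersolution of
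\begin{equation}\label{graph}
v_t=\hat M(\nabla v)\big(\tr[\nabla^2\hat W_j(\nabla v)\nabla^2v]+c\big),
\end{equation}
then $x_n-v(\bar x,t)$ is a subsolution of \eqref{lse-j}. The same holds with sub- and supersolutions exchanged.

\begin{lemma}\label{le:flat}
There are $\eta\in(0,\frac13)$ and $j_0$ such that, for $j\geq j_0$ and $|q|<3\eta$, the value $\hat W_j(q)$ depends only on $q'$.
\end{lemma}

\begin{proof}
Choose $\eta$ and $j_0$ so that $\xi\cdot p(q)\leq(1-1/j_0)W(p(q))$ for $|q|<3\eta$ and all vertices $\xi\notin F$. For $j\geq j_0$ these vertices do not contribute to the sum, and $\hat W_j(q)$ is the unique $\lambda>0$ with $\sum_{\xi\in F}\theta_j(\xi\cdot p(q)/\lambda)=1$. For $\xi\in F$ we have $\xi-e\in Z$, and hence $\xi\cdot p(q)=1-q'\cdot(\xi-e)$.
\end{proof}

The next estimate is independent of the ellipticity of $W_j$, and its bound is integrable in time. We divide the speed by a positive supersolution of the linearized equation, a device due to K.~Tso \cite{Ts}. Here the supersolution is made from the energy density.

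\begin{lemma}\label{le:speed}
Let $v_0$ be a compactly supported Lipschitz function on $\nu_0^\perp$ with $|\nabla v_0|\leq\eta$. Then \eqref{graph} has a continuous viscosity solution $v=v_j$ on $\nu_0^\perp\times[0,1]$ with initial data $v_0$, locally Lipschitz for $t>0$, such that
\begin{equation}\label{bounds}
|\nabla v|\leq\eta,\qquad|v_t|\leq C_1t^{-1/2}.
\end{equation}
The constant $C_1$ does not depend on $j$.
\end{lemma}

\begin{proof}
Add $\delta|q|^2$ to $\hat W_j$ and call the result $\hat W$. Mollify $\hat M$ and $v_0$, and extend $v_0$ periodically with a large period. Modify the coefficients for $|q|>1$ so that the equation is uniformly parabolic. It then has a smooth periodic solution \cite[Chapter~XII]{Li}, and $|\nabla v|\leq\eta$ by comparison with translations. It suffices to prove \eqref{bounds} uniformly for these solutions. Indeed, they are then equicontinuous, and any limit is a viscosity solution of \eqref{graph}.

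Write $A:=\nabla^2\hat W(\nabla v)$, and let $L=\partial_t-\hat M\tr[A\nabla^2\,\cdot\,]-b\cdot\nabla$ be the linearization of the equation at $v$. Then $Lv_t=0$ and $Lv_{x_i}=0$. Set
\[
h:=1+\max_{|q|\leq1}\hat W(q)-\hat W(\nabla v),\qquad M_+:=\max_{|q|\leq1}\hat M(q).
\]
We have $1\leq h\leq C$ with $C$ independent of $j$ and $\delta$. Since $A\nabla^2v$ has real eigenvalues,
\[
Lh=\hat M\tr[(A\nabla^2v)^2]\geq\frac{\hat M(\tr[A\nabla^2v])^2}{n-1}\geq\frac{(v_t-c\hat M)^2}{(n-1)M_+}.
\]
Let $\sigma:=\pm v_t/h$. Then $hL\sigma-2\hat MA\nabla h\cdot\nabla\sigma=-\sigma Lh$. At a spatial maximum of $\sigma$ where $\sigma\geq2|c|M_+$, this gives
\[
\sigma_t\leq-\frac{\sigma^3}{4(n-1)M_+}.
\]
Hence $\sigma\leq2|c|M_++(2(n-1)M_+/t)^{1/2}$, and \eqref{bounds} follows.
\end{proof}

Together, the two lemmas allow us to bend the graph in the directions of $Y$.

\begin{lemma}\label{le:bend}
There is a constant $C_2$ with the following property. Suppose that $\varphi=\varphi(y,t)$ is $C^2$ on an open subset of $Y\times(0,1)$, and that there
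\[
|\nabla\varphi|\leq\eta,\qquad\varphi_t\geq C_2t^{-1/2}|\nabla\varphi|.
\]
Then for $j\geq j_0$ the function $v_j+\varphi$ is a supersolution, and $v_j-\varphi$ is a subsolution, of \eqref{graph} wherever $\varphi$ is defined.
\end{lemma}

\begin{proof}
Let $\phi+\varphi$ be a test function touching $v_j+\varphi$ from below. At the touching point put $q:=\nabla\phi$ and $k:=\tr[\nabla^2\hat W_j(q)\nabla^2\phi]+c$. Since $\phi$ touches $v_j$, we have $\phi_t\geq\hat M(q)k$, $|q|\leq\eta$ and $|\phi_t|\leq C_1t^{-1/2}$. By Lemma~\ref{le:flat}, $k$ does not change when $\phi$ is replaced by $\phi+\varphi$. Let $C_2$ be $C_1$ times the Lipschitz constant of $\hat M$ on the unit ball, divided by its minimum there. Then
\[
\hat M(q+\nabla\varphi)k\leq\frac{\hat M(q+\nabla\varphi)}{\hat M(q)}\,\phi_t\leq\phi_t+C_2t^{-1/2}|\nabla\varphi|\leq\phi_t+\varphi_t.
\]
The proof for $v_j-\varphi$ is symmetric.
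\end{proof}

\section{Localization of the flow}\label{sec:local}

In this section $E_0$ satisfies the assumptions of Theorem~\ref{th:wellposed}. We compare the flow near $x_0\in\Sigma$ with the flow of a graph. Lemma~\ref{le:bend} takes care of the lateral boundary in the directions of $Y$. No cut-off is available in the directions of $Z$, in which the operator is nonlocal. There we place the boundary at points whose normals belong to smaller faces of $\Wulff$, and argue by induction.

\begin{definition}
Let $O\subset\R^n$ be open and let $\JJ\subset\N$ be infinite. A function $U$ on $O\times[0,1]$ is a \emph{local flow on $O$ along $\JJ$} if $\sign U(\cdot,0)=\sign u_0$ in $O$, and $U$ is the locally uniform limit, as $j\to\infty$ in $\JJ$, of functions $U_j\in C(O\times[0,1])$ that solve \eqref{lse-j} in $O\times(0,1)$.
\end{definition}

\begin{proposition}\label{pr:local}
Let $x_0\in\Sigma$, let $O\supset K_{x_0}$ be open, and let $\JJ\subset\N$ be infinite. Use the coordinates of Section~\ref{sec:graph} for $\nu_0=\nu(x_0)$, with the origin at $x_0$. There is a function $v$ satisfying \eqref{bounds} such that every local flow $U$ on $O$ along $\JJ$ satisfies
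\[
\sign U(x,t)=\sign\big(x_n-v(\bar x,t)\big)
\]
in some neighborhood of $(x_0,0)$. In particular, any two such local flows have the same sign near $(x_0,0)$.
\end{proposition}

\begin{proof}
We use induction on $k:=\dim Z$, and write $K:=K_{x_0}$. The induction hypothesis is not used when $k=0$. Recall that $\partial W(p)\subset F$ for $p$ close to $\nu_0$, and that $\partial W(p)$ is a proper face of $F$ if in addition $p\not\perp Z$.

\emph{Step 1. The graph.} The compact set $K$ lies in $Z$, and $\nu=\nu_0$ on $K$. Hence there are a neighborhood $D$ of $K$ in $\nu_0^\perp$, a number $b>0$ and a function $g\in C^{n-1}(D)$ with $|g|<b$, such that $D\times[-b,b]\subset O$ and $\sign u_0=\sign(x_n-g(\bar x))$ in this cylinder. Both $g$ and $\nabla g$ vanish on $K$.

Multiply $g$ by a cut-off function that equals $1$ on the $\rho$-neighborhood of $K$, vanishes outside the $2\rho$-neighborhood, and has gradient at most $2/\rho$. For small $\rho$ the product $v_0$ satisfies $|\nabla v_0|\leq\eta$. We shrink $D$ so that $v_0=g$ on $D$, and set $O_1:=D\times(-b,b)$.

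Let $v_j$ be given by Lemma~\ref{le:speed}. After passing to an infinite subset of $\JJ$, we have $v_j\to v$ locally uniformly. Then
\[
w(x,t):=x_n-v(\bar x,t)
\]
is a local flow on $O_1$ along $\JJ$. So is any given local flow $U$ from the statement.

\emph{Step 2. The boundary in the directions of $Z$.} We first claim that $K_x\subset O_1$ for all $x\in\Sigma$ close enough to $K$. Let $x_i\in\Sigma$ converge to a point of $K$. Along a subsequence, $K_{x_i}$ converges in the Hausdorff distance to a connected set $K^*\subset\Sigma$ that meets $K$. We have $K^*\subset Z$, because $Z_{x_i}\subset Z$ for large $i$. We also have $\nu=\nu_0$ on $K^*$, because $\nu=\nu(x_i)$ on $K_{x_i}$. Hence $K^*\subset K$, which proves the claim.

Let $\mathcal C$ be the set of critical points of the restriction of $g$ to $D\cap Z$. These are exactly the points $x'$ for which the normal at $x'+g(x')e$ is orthogonal to $Z$. Since $k\leq n-1$, the Morse--Sard theorem shows that $g$ is constant on every connected subset of $\mathcal C$. Thus the component of $\mathcal C$ containing $K$ lies in $\{g=0\}$, and so it equals $K$. A compact component of a locally compact Hausdorff space has arbitrarily small compact open neighborhoods. Therefore $K$ has arbitrarily small open neighborhoods $\Omega$ in $Z$ with $\overline\Omega\subset D$ and $\partial\Omega\cap\mathcal C=\emptyset$. For $k=0$ we take $\Omega=\{0\}$ and $\partial\Omega=\emptyset$.

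If $\Omega$ is small enough, every point $x_1=x'+g(x')e$ with $x'\in\partial\Omega$ satisfies $K_{x_1}\subset O_1$ and $\dim Z_{x_1}<k$. By the induction hypothesis, $\sign U=\sign w$ near $(x_1,0)$. The same is true near $(x,0)$ for $x\in(D\times[-b,b])\setminus\Sigma$, by continuity. By compactness there are $r,T>0$ such that, with $B_r:=\{y\in Y:|y|<r\}$, we have $\overline\Omega\times\overline B_r\subset D$ and
\begin{equation}\label{lateral}
\sign U=\sign w\quad\text{on }\Big(\big(\partial\Omega\times\overline B_r\times[-b,b]\big)\cup\big(\overline\Omega\times\overline B_r\times\{\pm b\}\big)\Big)\times[0,T].
\end{equation}

\emph{Step 3. The boundary in the directions of $Y$.} Let $Q:=\Omega\times B_r\times(-b,b)$ and
\[
\varphi(y,t):=\gamma\big(|y|-\tfrac r2+2C_2\sqrt t\big)_+^3.
\]
Decrease $T$ so that $2C_2\sqrt T\leq r/4$. Then $\varphi=0$ for $|y|\leq r/4$. Fix $\gamma>0$ so small that Lemma~\ref{le:bend} applies in $B_r\times(0,T)$. For $|y|=r$ we have $\varphi\geq\gamma(r/2)^3$. After decreasing $T$ again, continuity gives $\sign U=\sign w$ at all points of $\overline Q\times[0,T]$ where $|w|\geq\gamma(r/2)^3$. Together with \eqref{lateral}, this shows that on the parabolic boundary of $Q\times(0,T)$
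\begin{equation}\label{implications}
w>\varphi\ \Longrightarrow\ U>0,\qquad w<-\varphi\ \Longrightarrow\ U<0.
\end{equation}

\emph{Step 4. Comparison.} Fix $\alpha>0$ and set $\omega_j:=x_n-v_j-\varphi$. By Lemma~\ref{le:bend}, $\omega_j$ is a subsolution of \eqref{lse-j} in $Q\times(0,T)$. By \eqref{implications} and uniform convergence, there is $\vartheta>0$ such that, for large $j\in\JJ$, we have $U_j\geq\vartheta$ at all points of the parabolic boundary where $\omega_j\geq\alpha$.

Take a continuous nondecreasing function $\Theta$ that equals $\vartheta$ on $[2\alpha,\infty)$ and is below all values of the functions $U_j$ in $\overline Q\times[0,T]$ on $(-\infty,\alpha]$. Then $\Theta(\omega_j)\leq U_j$ on the parabolic boundary, and hence in $Q\times(0,T)$. In the limit, $U\geq\vartheta$ wherever $w-\varphi>2\alpha$. Since $\alpha$ is arbitrary, the first implication in \eqref{implications} holds in all of $Q\times[0,T)$. The second follows in the same way.

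Where $\varphi=0$, the continuous function $U$ is therefore positive above the graph of $v$ and negative below it. It then vanishes on the graph, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:wellposed} and~\ref{th:locality}]
The solution $u$ is a local flow on $\R^n$. The solution for any other initial set is a local flow on every open set in which that set agrees with $E_0$. Thus Theorem~\ref{th:locality} is contained in Proposition~\ref{pr:local}.

Next, cover $\Sigma$ by finitely many of the neighborhoods that the proposition provides for $u$. Outside their union $|u_0|$ is bounded away from zero, so $u\neq0$ there for a short time. This proves Theorem~\ref{th:wellposed}(a).

For (b), the comparison principle \cite[Theorem~1.4]{GP18} shows that the solutions $u^i$ for $E_0^i$ converge uniformly to $u$. Their zero sets at time $t$ thus eventually lie in any neighborhood of $\Sigma_t$. Conversely, by (a), $u(\cdot,t)$ takes both signs in every ball centered on $\Sigma_t$, so $u^i(\cdot,t)$ has a zero in this ball for large $i$.
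\end{proof}

\section{Barriers for the cubic anisotropy}\label{sec:barriers}

From now on $n=3$, $c=0$ and $W(p)=|p|_1$. We write $m_-:=\min m$ and $m_+:=\max m$. The space $Z(p)$ is spanned by the coordinate vectors $e_i$ with $p_i=0$. Points of $\R^3$ are denoted by $X$. All boxes, polygons and segments are closed, with sides parallel to the axes.

\subsection{Viscosity subsolutions}
We recall \cite[Definitions~4.7 and~4.8]{GP18}. Given $p\in\R^3$, write $X=X'+X''$ with $X'\in Z(p)$ and $X''\perp Z(p)$. A test function at $(\hat X,\hat t)$ has the form
\[
\phi(X,t)=\psi(X')+f(X'')+p\cdot X+g(t).
\]
Here $f$ and $g$ are $C^1$, $\nabla f(\hat X'')=0$, and $\psi$ is an admissible support function that vanishes near $\hat X'$. Such a $\psi$ has a \emph{minimal divergence} $\Lambda[\psi]\in L^2(\{\psi=0\})$, which is zero if $Z(p)=\{0\}$. An upper semicontinuous function $U$ is a subsolution of \eqref{lse} if the following holds: whenever $U-\phi(\cdot-h,\cdot)$ has a global maximum at $(\hat X,\hat t)$ for all small $h\in Z(p)$, there is a ball $B\subset Z(p)$ centered at $\hat X'$ with
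\begin{equation}\label{visc}
g'(\hat t)\leq M(p)\essinf_B\Lambda[\psi].
\end{equation}

We need only the following property of admissible functions; see \cite[Sections~2.2 and~4]{GP16} and \cite[Remark~2.2]{GP20}. There is a periodic Lipschitz function $\psi_0$ that has the same sign as $\psi$ on any prescribed bounded set containing $\{\psi=0\}$. Its resolvents $\psi_\alpha$, $\alpha>0$, are Lipschitz and satisfy
\begin{equation}\label{resolvent}
\psi_\alpha-\alpha\divo\zeta_\alpha=\psi_0,\qquad|\zeta_\alpha|_\infty\leq1,\qquad\zeta_\alpha\cdot\nabla\psi_\alpha=|\nabla\psi_\alpha|_1
\end{equation}
for some vector fields $\zeta_\alpha$. As $\alpha\to0$, we have $\psi_\alpha\to\psi_0$ uniformly and $\divo\zeta_\alpha\to\Lambda[\psi]$ in $L^2(\{\psi=0\})$.

\subsection{A criterion for barriers}
For a segment or a Lipschitz polygon $P$, and a Lipschitz function $w\geq0$ on $P$, set
\[
\FF_P(w):=\int_P|\nabla w|_1-\int_{\partial P}w.
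\]
For a segment $I=[\alpha,\beta]$ we have
\begin{equation}\label{lines}
\begin{aligned}
\FF_I(w)&\geq-2\min_Iw,\\
\FF_I(w)&=2\int_I(w')_-\geq2\big(w(s)-w(s')\big)_+&&\text{if }w(\alpha)=0\text{ and }s\leq s',\\
\FF_I(w)&\geq2\max_Iw&&\text{if }w(\alpha)=w(\beta)=0.
\end{aligned}
\end{equation}
The second line has a mirror version for $w(\beta)=0$. For a polygon, $\FF_P$ is the integral of $\FF_I$ over its maximal segments $I$ in both coordinate directions.

Let $S\subset\R^3\times[0,T]$ be compact, with time slices $S(t)$. A pair $(\nu,V)$ with $|\nu|=1$ and $V\in\R$ is a \emph{contact element} at $(\hat X,\hat t)\in S$ if
\[
\nu\cdot(X-\hat X)-V(t-\hat t)\leq o\big(|X-\hat X|+|t-\hat t|\big)\qquad\text{for }(X,t)\in S.
\]
A point $X\in S(\hat t)\cap(\hat X+Z(\nu))$ is an \emph{anchor} if there is a vector $e\perp Z(\nu)$ with $\nu\cdot e>0$ such that $X+se\in S(\hat t)$ for all small $s>0$. Interior points of $S(\hat t)$ have no contact elements, and those in $\hat X+Z(\nu)$ are anchors.

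\begin{definition}\label{de:barrier}
The set $S$ is a \emph{barrier} if the following holds at every $(\hat X,\hat t)\in S$ with $0<\hat t<T$.
\begin{enumerate}
\item[(a)] $(\hat X,\hat t)$ is a limit of points of $S$ with $t<\hat t$.
\item[(b)] For each contact element $(\nu,V)$ with $Z(\nu)=\{0\}$ we have $V\leq0$.
\item[(c)] For each other contact element there are a segment or Lipschitz polygon $P$ of dimension $\dim Z(\nu)$ with $\hat X\in P\subset S(\hat t)\cap(\hat X+Z(\nu))$, a compact set $P_+\subset P$ of anchors, and $\lambda\in\R$, such that $V\leq\min(m_-\lambda,m_+\lambda)$ and
\begin{equation}\label{poincare}
\FF_P(w)\geq\lambda\int_Pw\quad\text{for all Lipschitz $w\geq0$ that vanish on }P_+.
\end{equation}
\end{enumerate}
\end{definition}

By \eqref{lines}, a segment $I$ satisfies \eqref{poincare} with $\lambda=-2/|I|$, $0$ or $2/|I|$ when none, one or both of its ends are anchors, respectively. A rectangle with two adjacent sides consisting of anchors satisfies it with $\lambda=0$.

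We will also use the following remark. Suppose that near $(\hat X,\hat t)$ the set $S$ contains a smoothly moving box, and that $\hat X$ lies in this box at time $\hat t$. Then $\nu$ lies in the normal cone of the box at $\hat X$, and $V=\sum_i|\nu_i|V_i$, where the $V_i$ are the outward speeds of the corresponding faces.

\begin{proposition}\label{pr:barrier}
Let $S$ be a barrier. If $u_0\geq0$ on $S(0)$, then $u(\cdot,t)\geq0$ on $S(t)$ for $t<T$. The same holds with both inequalities reversed.
\end{proposition}

\begin{proof}
The function $-u$ solves \eqref{lse} with the mobility $m(-\,\cdot)$, so it is enough to prove the first statement. Let $U:=0$ on $S$ and $U:=-1$ elsewhere. Then $U(\cdot,0)\leq u_0$. By the comparison principle \cite[Theorem~1.4]{GP18}, which applies to semicontinuous functions that are constant outside a compact set, we only need to show that $U$ is a subsolution.

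Take a test function as above. If $(\hat X,\hat t)\notin S$, then $\phi$ has a local minimum there, so $p=0$ and $g'(\hat t)=0$. Suppose that $(\hat X,\hat t)\in S$. Then for small $h\in Z(p)$
\begin{equation}\label{touch}
\phi(X-h,t)\geq\phi(\hat X-h,\hat t)\qquad\text{on }S.
\end{equation}
If $p=0$, then $g'(\hat t)\leq0$ by (a), which is \eqref{visc}. Otherwise $(\nu,V):=(-p,g'(\hat t))/|p|$ is a contact element. If $Z(p)=\{0\}$, then \eqref{visc} follows from (b).

In the remaining case take $P$, $P_+$ and $\lambda$ from (c), and identify $\hat X+Z(p)$ with $Z(p)$ by projection. Since $p\perp Z(p)$, \eqref{touch} gives $\psi(\cdot-h)\geq0$ on $P$. At an anchor it gives $\psi(X'-h)\geq s|p|\,\nu\cdot e-o(s)$, so $\psi(\cdot-h)>0$ on $P_+$. Choose a small $h$ for which $\hat X'+h$ is interior to $P$, and translate $P$ and $P_+$ by $-h$. Now $\hat X'$ is interior to $P$, $\psi\geq0$ on $P$, and $\psi>0$ on $P_+$. It remains to show that $\Lambda[\psi]\geq\lambda$ a.e.\ on $P\cap\{\psi=0\}$.

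Let $w:=(\alpha\lambda-\psi_\alpha)_+$. For small $\alpha$ it vanishes on $P_+$. By \eqref{resolvent}, $-\zeta_\alpha\cdot\nabla w=|\nabla w|_1$, and the normal trace of $\zeta_\alpha$ on $\partial P$ is at most $1$ in absolute value. Integration by parts and \eqref{poincare} yield
\[
\int_Pw\divo\zeta_\alpha\geq\FF_P(w)\geq\lambda\int_Pw.
\]
But on $P\cap\{w>0\}$ we have $\divo\zeta_\alpha\leq\psi_\alpha/\alpha<\lambda$. Hence $w=0$ on $P$, and so $\divo\zeta_\alpha=\psi_\alpha/\alpha\geq\lambda$ on $P\cap\{\psi=0\}$. We conclude by letting $\alpha\to0$.
\end{proof}

Our first barrier is made of shrinking Wulff shapes.

\begin{lemma}\label{le:cubes}
Let $E$ be a bounded open set, and let $d$ be the distance to its complement in the maximum norm. There is a barrier $S_0$ with $S_0(0)\subset\overline E$ and $S_0(t)\supset\{d>2\sqrt{m_+t}\}$.
\end{lemma}

\begin{proof}
Let $S_0(t)$ be the union of the cubes with center $X$ and half-side $r=(d(X)^2-4m_+t)^{1/2}$, over all $X\in\overline E$ with $d(X)^2\geq4m_+t$. Then $S_0$ is compact, and (a) is clear. There is no contact element at a cube with $r=0$, because that cube grows like a square root backward in time. At a cube with $r>0$ we have $V=r'|\nu|_1\leq-2m_+/r$. Its edges and faces satisfy \eqref{poincare} with $\lambda=-2/r$ and $P_+=\emptyset$.
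\end{proof}

\section{Construction of a fattening surface}\label{sec:example}

\subsection{The surface}
Write $X=(x,y,z)$ and $\ell:=\pi/2$. Distances are measured in the maximum norm. We start from the set $E^*:=\{\Phi<0\}$, where
\[
\Phi(X):=\sin x\cos y\cos z+\cos x\sin y\sin z.
\]
Near the $z$-axis it resembles a solid helicoid. The maps
\[
\tau(x,y,z):=(y,x,\ell-z),\qquad R(x,y,z):=(-x,-y,z)
\]
satisfy $\Phi\circ\tau=\Phi$ and $\Phi\circ R=-\Phi$, and both take barriers to barriers. They preserve the tree
\[
\Gamma:=\big(\{(0,0)\}\times[-\ell,2\ell]\big)\cup\big(\{0\}\times[-\ell,\ell]\times\{0\}\big)\cup\big([-\ell,\ell]\times\{(0,\ell)\}\big).
\]
On $\Gamma$ we have $\Phi=0$ and $|\nabla\Phi|=1$. A regular neighborhood of $\Gamma$ in $\partial E^*$ is therefore a smooth closed disk. Thickening this disk into $E^*$ and rounding the corners, we obtain a domain $E^{**}$, bounded by a smooth sphere, that coincides with $E^*$ in the $5\rho$-neighborhood of $\Gamma$ for some small $\rho>0$.

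We call the six endpoints of $\Gamma$ \emph{leaves}. At the leaves $(0,\ell,0)$, $(0,-\ell,0)$ and $(0,0,-\ell)$ we use, respectively, the coordinates
\[
(r,s,h)=(x,\,y-\ell,\,z),\qquad(x,\,-y-\ell,\,-z),\qquad(x,\,-z-\ell,\,-y).
\]
At the other three leaves we use their images under $\tau$. In each \emph{leaf cube} $|r|,|s|,|h|\leq4\rho$ we have
\[
E^*=\{\tan h<\tan r\tan s\},\qquad\Gamma=\{r=h=0,\ s\leq0\}.
\]
Fix a smooth function $\chi(r,s)$ with values in $[0,1]$, even in each variable, that vanishes exactly on $[-\rho,\rho]^2$ and equals $1$ outside $(-2\rho,2\rho)^2$. We obtain $E_0$ by replacing $E^{**}$ in each leaf cube with
\begin{equation}\label{flattened}
\{\tan h<\chi(r,s)\tan r\tan s\}.
\end{equation}
Then $\Sigma=\partial E_0$ is a smooth embedded sphere. It contains $\Gamma$ and the six \emph{flat squares} $[-\rho,\rho]^2\times\{0\}$. In the $5\rho$-neighborhood of $\Gamma$, the map $\tau$ preserves $E_0$, and $R$ exchanges the two sides of $\Sigma$.

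We now build a barrier $S=S_0\cup H\cup G$ with $S(0)\subset\overline{E_0}$, where $S_0$ is given by Lemma~\ref{le:cubes} for $E=E_0$. The conditions of Definition~\ref{de:barrier} at points of $S_0$ are inherited by any larger set, so we only have to check them on $H$ and $G$. Throughout, $T$ is as small as needed.

\subsection{The flat squares}
Let $\gamma(t):=C_3t^{1/2}$ and $\beta(t):=C_4t^{3/2}$. In each leaf cube define
\[
D(t):=[-\rho,\rho]^2\cup[\gamma,3\rho]^2\cup[-3\rho,-\gamma]^2,\qquad H(t):=D(t)\times[-\rho,-\beta].
\]
By \eqref{flattened}, $H(0)\subset\overline{E_0}$. We call the sides of $D(t)$ and $H(t)$ on which $|r|=3\rho$ or $|s|=3\rho$ \emph{outer}. On the outer sides of $H(t)$, the Lipschitz function $\chi\tan r\tan s-\tan h$ is at least $3\rho\gamma$. We can thus fix $C_3$, independently of $C_4$, so that the outer sides and the bottom $h=-\rho$ lie in the interior of $S_0(t)$ for small $t>0$.

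\begin{lemma}\label{le:squares}
If $C_4$ is large and $T$ is small, then $S_0\cup H$ is a barrier.
\end{lemma}

\begin{proof}
In each leaf cube, $H$ is a union of three boxes, none of whose faces moves outward. So (a) holds, and every contact element at a point $\hat X\in H(t)$ has $V\leq0$. In particular, (b) holds. Note that $\hat X$ is not on the bottom.

Every maximal segment of $D(t)$ on which the fixed coordinate has absolute value at least $\gamma$ ends on an outer side. Suppose that $\nu$ has a nonzero $r$-component. Then $|r|\geq\gamma$ at $\hat X$. The section of $H(t)$ through $\hat X$ with $r$ fixed is thus a rectangle with two adjacent sides in the interior of $S_0(t)$. This rectangle, or a segment across it, gives (c) with $\lambda=0$. The same applies if $\nu$ has a nonzero $s$-component.

It remains to consider the normal of the top, for which $V=-\beta'$. Let $P$ be the top, identified with $D(t)$, and let $P_+$ be the union of its outer sides. Take $w$ as in \eqref{poincare}. Let $\FF_+\geq0$ be the contribution to $\FF_P(w)$ of the segments that end on $P_+$. Let $\mu$ be the supremum of $\min_Iw$ over the remaining segments $I$. These form two families of width $2\gamma$, so
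\[
\FF_P(w)\geq\FF_+-8\gamma\mu.
\]

Consider one of the remaining segments, say $I=\{r_0\}\times[-\rho,\rho]$ with $|r_0|<\gamma$. For $\gamma<s<\rho$, the segment $I_s=[-\rho,3\rho]\times\{s\}$ has an anchor at its right end. By \eqref{lines},
\[
\min_Iw\leq w(r_0,s)\leq w(r,s)+\tfrac12\FF_{I_s}(w)\qquad\text{for }-\rho<r<-\gamma.
\]
Assume that $\gamma\leq\rho/8$. Averaging over these $r$ and $s$ gives $\mu\leq4\rho^{-2}\int_Pw+\rho^{-1}\FF_+$. Hence \eqref{poincare} holds with $\lambda=-32\gamma/\rho^2$. Finally, $-\beta'\leq m_+\lambda$ if $C_4\geq32m_+C_3/\rho^2$.
\end{proof}

\subsection{The growing part}
Let
\[
a=a(t):=\frac{c_0t}{|\log t|},\qquad c_0:=\frac{m_-}{128},\qquad\e:=\frac a6,
\]
with $a(0):=0$. For small $t>0$ we have
\begin{equation}\label{rates}
\e>\beta,\qquad0<a'\leq\frac{m_-}{32|\log a|}.
\end{equation}
Define the time-dependent sets
\begin{align*}
A&:=\{x\leq a,\ y\leq a,\ \e\leq z\leq\ell-\e\},&B&:=\{x\leq a,\ y\geq\e,\ z\leq-\e\},\\
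C&:=\{x\leq a,\ \e\leq y\leq a,\ |z|\leq\e\},&L&:=\{a\leq x\leq-yz/2\}.
\end{align*}
The boxes $B$, $A$, $\tau B$ are three consecutive steps of a spiral staircase. They are joined by the bridges $C$ and $\tau C$, and the slopes $L$ and $\tau L$ rest on them. Fix $\delta\in(0,\rho/2)$, let $N:=\{\dist(\cdot,\Gamma)\leq\delta\}$, and set
\[
G(t):=N\cap(A\cup B\cup C\cup L\cup\tau B\cup\tau C\cup\tau L).
\]
This defines a compact, $\tau$-invariant subset $G$ of space-time. On $L\cap N$ we have $|y|,|z|<4$, and therefore $|y|,|z|\geq a/2$. From this and the definitions of the boxes,
\begin{equation}\label{below}
h\leq-\e\quad\text{on the part of $G(t)$ in any leaf cube.}
\end{equation}

We first show that the cut made by $N$ is hidden inside the previous barrier.

\begin{lemma}\label{le:hidden}
We have $G(0)\subset\overline{E_0}$. For small $t>0$, every point of $G(t)$ that is at distance $\delta$ from $\Gamma$, or at distance at most $\delta$ from a leaf, is interior to $S_0(t)\cup H(t)$.
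\end{lemma}

\begin{proof}
We claim that $\Phi<0$ at the points of $G(0)\setminus\Gamma$ with $|x|,|y|<\ell$ and $-\ell<z<2\ell$. At $t=0$, both terms of $\Phi$ are nonpositive at such points of $A\cup B\supset C$, and they vanish together only on $\Gamma$. A point of $L$ lies on $\Gamma$ if $yz=0$, and in $\tau B$ if $z\geq\ell$. At the other points of $L\cap N$ we have $0\leq x\leq\delta$ and
\[
\tan x\leq2x\leq|yz|<\tan|y|\tan|z|,
\]
so $\Phi<0$. The claim follows by $\tau$-symmetry.

In a leaf cube, a point with $\Phi<0$ and $h\leq0$ belongs to \eqref{flattened} unless it lies on the flat square. The points of $G(0)$ not covered by the claim have $|r|,|s|\leq\delta$ and $h\leq0$, so they lie on or below a flat square. Hence $G(0)$ is contained in the union of $E_0$, $\Gamma$ and the flat squares. Moreover, $r\leq0$ at the points of $G(0)$ on a flat square.

By \eqref{rates} and \eqref{below}, points of $G(t)$ within distance $\delta$ of a leaf are interior to $H(t)$. Now let $X_i\in G(t_i)$, where $0<t_i\to0$, $\dist(X_i,\Gamma)=\delta$ and $X_i\to X$. Then $X\in G(0)\setminus\Gamma$. If $X\in E_0$, then $X_i$ is interior to $S_0(t_i)$ for large $i$. Otherwise $X$ lies on a flat square, with $-\delta\leq r\leq0$ and $-\rho\leq s\leq\delta$. Since $X\notin\Gamma$, we get $(r,s)\in(-\rho,\rho)^2\cup(-3\rho,0)^2$. A fixed neighborhood of $(r,s)$ then lies in $D(t_i)$ for large $i$, and $X_i$ is interior to $H(t_i)$ by \eqref{rates} and \eqref{below}. The lemma follows by compactness.
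\end{proof}

The next lemma gives the force that drives the growth. Let $P$ be the polygon in the plane $x=a$ that is given in the variables $(y,z)$ by
\[
\Big(\big([-\ell,a]\times[\e,\ell+\e]\big)\cup\big([\e,a]\times[-\e,\e]\big)\cup\big([\e,\ell]\times[-\ell,-\e]\big)\Big)\cap\big\{\min(|y|,|z|)\leq\delta\big\}.
\]
It is the union of the faces $x=a$ of $A$, $\tau C$, $C$ and $B$ within $N$, cut off at the leaves. Let $P_+$ be the set of its points with
\[
-yz\geq4a,\quad\text{or}\quad z=\ell+\e,\quad\text{or}\quad z=-\ell,\quad\text{or}\quad|y|=\ell.
\]
These points are anchors of $S(t)$ for $\nu=e_1$. In the first two cases the direction $e_1$ leads into $L$ and $\tau B$, respectively. In the other two cases the points are interior, by Lemma~\ref{le:hidden}.

\begin{lemma}\label{le:force}
For small $t>0$, the pair $P$, $P_+$ satisfies \eqref{poincare} with $\lambda=(32|\log a|)^{-1}$.
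\end{lemma}

\begin{proof}
We may assume that $4a\leq\delta^2$. Take $w$ as in \eqref{poincare} and set
\[
\mu:=\frac1{a-\e}\int_\e^a\max_zw(y,z)\,dy.
\]
Every maximal segment of $P$ in the $z$-direction has an end in $P_+$, and those with $\e\leq y\leq a$ have both ends in $P_+$. By \eqref{lines}, these segments contribute at least $2(a-\e)\mu$ to $\FF_P(w)$.

Let $I_z$ be the maximal segment in the $y$-direction at height $z$. For $|z|<\e$ it is $[\e,a]$, and $\FF_{I_z}(w)\geq-2\mu$. For $z>\e$ its left end is in $P_+$, and for $z<-\e$ its right end is. With $\FF_+:=\int_{|z|>\e}\FF_{I_z}(w)\,dz\geq0$, we obtain
\begin{equation}\label{gain}
\FF_P(w)\geq2(a-\e)\mu-4\e\mu+\FF_+=a\mu+\FF_+.
\end{equation}

Now let $(y,z)\in P$ with $y\notin[\e,a]$. This point lies between the anchored end of $I_z$ and the strip $\e\leq y\leq a$. So \eqref{lines} gives $w(y,z)\leq w(y',z)+\frac12\FF_{I_z}(w)$ for all $y'\in[\e,a]$, and hence
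\[
w(y,z)\leq\mu+\tfrac12\FF_{I_z}(w).
\]
On the strip itself, the average of $w(\cdot,z)$ is at most $\mu$. The strip meets $P_+$ only at its ends, $w$ vanishes on $P_+$, and $|I_z|\leq2$. Therefore
\[
\int_Pw\leq|P\setminus P_+|\,\mu+\FF_+.
\]
Finally, $P\setminus P_+$ is contained in $[-2,2]^2\cap\{|yz|<4a\}$, which has area $16a(1+|\log a|)\leq32a|\log a|$. Together with \eqref{gain}, this proves the lemma.
\end{proof}

\begin{proposition}\label{pr:S}
For small $T$, the set $S=S_0\cup H\cup G$ is a barrier.
\end{proposition}

\begin{proof}
By Lemmas~\ref{le:squares} and~\ref{le:hidden}, we only need to consider points $\hat X\in G(\hat t)$ with $\dist(\hat X,\Gamma)<\delta$ that are farther than $\delta$ from all leaves. Condition (a) holds there, because the boxes move continuously and $L$ decreases in time. Let $(\nu,V)$ be a contact element. The argument below uses only $G$ and Lemma~\ref{le:hidden}, so by $\tau$-symmetry we may assume that $\hat X$ lies in $L$, $B$, $C$ or $A\cap\{z\leq\ell/2\}$.

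\emph{The slopes.} Suppose that $\hat X\in L$. Near $(\hat X,\hat t)$, the set $G$ contains the stationary set $\{x\leq-yz/2\}$. Indeed, $x$, $|y|$ and $|z|$ exceed $\e$ there, so the points with $x<a$ lie in $B$ if $z<0$, and in $A\cup\tau C\cup\tau B$ if $z>0$. Hence $V=0$ and $\nu$ is parallel to $(2,z,y)$, which has no zero component. Thus (b) holds.

In the other cases $\hat X$ lies in one of the boxes $A$, $B$, $C$. If $\hat X\in C$, then the line through $\hat X$ in the $z$-direction stays in $G(\hat t)$ near $\hat X$, so $\nu_3=0$. The edge $\{y=a,\ z=\e\}$ of $A$ and the edge $\{y=\e,\ z=-\e\}$ of $B$ lie in $C$. Consequently $\nu_2$ and $\nu_3$ are never both nonzero. The following three possibilities remain.

\emph{Advancing faces.} If $\nu=e_1$, then $\hat X\in P$ and $V=a'$. So (c) follows from Lemma~\ref{le:force} and \eqref{rates}. If $\nu=e_2$, then $\hat X$ lies on the face $y=a$ of $A$ or $C$, hence in $\tau P$, and the same argument applies.

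\emph{Retreating faces.} If $\nu$ is $-e_3$, $e_3$ or $-e_2$, then $V=-\e'<0$, and $\hat X$ lies, respectively, in the rectangle
\[
[-\delta,a]\times[-\ell,a]\times\{\e\},\quad[-\delta,a]\times[\e,\ell]\times\{-\e\},\quad[-\delta,a]\times\{\e\}\times[-\ell,\e].
\]
Each of these is contained in $G(\hat t)$. By Lemma~\ref{le:hidden}, its side $x=-\delta$ and its side at the leaf consist of anchors. So (c) holds with $\lambda=0$.

\emph{Edges.} Otherwise $\nu_1>0$ and exactly one other component of $\nu$ is nonzero. Then $\hat X$ lies on one of the four segments in $G(\hat t)$ listed below. Both ends of each segment are anchors. The table gives either a direction $e$ and the box into which it leads, or records that the end is near a leaf, in which case Lemma~\ref{le:hidden} applies.
\[
\begin{array}{c|l|l|l}
\text{signs of }\nu&\text{segment in the plane }x=a&\text{first end}&\text{second end}\\\hline
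(+,+,0)&y=a,\ \ -\e\leq z\leq\ell+\e&e_2\text{ into }B&e_1\text{ into }\tau B\\
(+,-,0)&y=\e,\ \ -\ell\leq z\leq\e&\text{leaf}&-e_2\text{ into }A\\
(+,0,-)&z=\e,\ \ -\ell\leq y\leq\e&\text{leaf}&-e_3\text{ into }C\\
(+,0,+)&z=-\e,\ \ a\leq y\leq\ell&e_3\text{ into }C&\text{leaf}
\end{array}
\]
The segments are shorter than $2$, so \eqref{poincare} holds with $\lambda=1$. Since $V\leq2a'\leq m_-$, condition (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fattening}]
We have $S(0)\subset\overline{E_0}$. By Propositions~\ref{pr:barrier} and~\ref{pr:S}, $u(\cdot,t)\leq0$ on $G(t)$ for small $t$.

The construction of $S$ used only that $E_0$ is bounded and open, and its shape in the $5\rho$-neighborhood of $\Gamma$. Let $E'$ be the complement of $\overline{E_0}$ in a large open ball. Then $RE'$ coincides with $E_0$ in that neighborhood, so there is a barrier that contains $G$ and starts inside $R\overline{E'}$. Its image under $R$ is a barrier that starts inside $\{u_0\geq0\}$. Hence $u(\cdot,t)\geq0$ on $RG(t)$ for small $t$.

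Both $G(t)$ and $RG(t)$ contain the box $[-a(t),a(t)]^2\times[\frac12,1]$. Therefore $u(\cdot,t)$ vanishes on it.
\end{proof}

\begin{thebibliography}{CMNP}

\bibitem[AG]{AG} S.~Angenent and M.~E.~Gurtin, \emph{Multiphase thermomechanics with interfacial structure. II. Evolution of an isothermal interface}, Arch. Rational Mech. Anal. \textbf{108} (1989), 323--391.

\bibitem[BCCN]{BCCN} G.~Bellettini, V.~Caselles, A.~Chambolle, and M.~Novaga, \emph{Crystalline mean curvature flow of convex sets}, Arch. Ration. Mech. Anal. \textbf{179} (2006), 109--152.

\bibitem[BN]{BN} G.~Bellettini and M.~Novaga, \emph{Approximation and comparison for nonsmooth anisotropic motion by mean curvature in $\R^N$}, Math. Models Methods Appl. Sci. \textbf{10} (2000), 1--10.

\bibitem[BNP]{BNP} G.~Bellettini, M.~Novaga, and M.~Paolini, \emph{Facet-breaking for three-dimensional crystals evolving by mean curvature}, Interfaces Free Bound. \textbf{1} (1999), 39--55.

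\bibitem[CKN]{CKN} A.~Cesaroni, H.~Kr\"oner, and M.~Novaga, \emph{Anisotropic mean curvature flow of Lipschitz graphs and convergence to self-similar solutions}, arXiv:2105.06359.

\bibitem[CMNP]{CMNP} A.~Chambolle, M.~Morini, M.~Novaga, and M.~Ponsiglione, \emph{Existence and uniqueness for anisotropic and crystalline mean curvature flows}, J. Amer. Math. Soc. \textbf{32} (2019), 779--824.

\bibitem[CMP]{CMP} A.~Chambolle, M.~Morini, and M.~Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. \textbf{70} (2017), 1084--1114.

\bibitem[CN]{CN} A.~Chambolle and M.~Novaga, \emph{Existence and uniqueness for planar anisotropic and crystalline curvature flow}, Variational methods for evolving objects, Adv. Stud. Pure Math., vol.~67, Math. Soc. Japan, Tokyo, 2015, pp.~87--113.

\bibitem[CGG]{CGG} Y.~G.~Chen, Y.~Giga, and S.~Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991), 749--786.

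\bibitem[Cl]{Cl} J.~Clutterbuck, \emph{Interior gradient estimates for anisotropic mean curvature flow}, arXiv:math/0510016.

\bibitem[ES]{ES} L.~C.~Evans and J.~Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991), 635--681.

\bibitem[GG]{GG} M.-H.~Giga and Y.~Giga, \emph{Generalized motion by nonlocal curvature in the plane}, Arch. Ration. Mech. Anal. \textbf{159} (2001), 295--333.

\bibitem[G]{G06} Y.~Giga, \emph{Surface evolution equations. A level set approach}, Monographs in Mathematics, vol.~99, Birkh\"auser, Basel, 2006.

\bibitem[GP1]{GP16} Y.~Giga and N.~Po\v z\'ar, \emph{A level set crystalline mean curvature flow of surfaces}, Adv. Differential Equations \textbf{21} (2016), 631--698.

\bibitem[GP2]{GP18} Y.~Giga and N.~Po\v z\'ar, \emph{Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow}, Comm. Pure Appl. Math. \textbf{71} (2018), 1461--1491. Numbering as in the arXiv version.

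\bibitem[GP3]{GP20} Y.~Giga and N.~Po\v z\'ar, \emph{Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term}, arXiv:2006.04375.

\bibitem[GP4]{GP22} Y.~Giga and N.~Po\v z\'ar, \emph{Motion by crystalline-like mean curvature: a survey}, arXiv:2112.05294.

\bibitem[IW]{IW} T.~Ilmanen and B.~White, \emph{Fattening in mean curvature flow}, arXiv preprint, 2024.

\bibitem[KKP]{KKP} I.~Kim, D.~Kwon, and N.~Po\v z\'ar, \emph{On volume-preserving crystalline mean curvature flow}, arXiv:2012.13839.

\bibitem[Li]{Li} G.~M.~Lieberman, \emph{Second order parabolic differential equations}, World Scientific, River Edge, NJ, 1996.

\bibitem[Ta]{Ta} J.~E.~Taylor, \emph{Constructions and conjectures in crystalline nondifferential geometry}, Differential geometry, Pitman Monogr. Surveys Pure Appl. Math., vol.~52, Longman, Harlow, 1991, pp.~321--336.

\bibitem[To]{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, Berlin, 1972.

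\bibitem[Ts]{Ts} K.~Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. \textbf{38} (1985), 867--882.

\end{thebibliography}
\end{document}
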